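# An Alexander–Hirschowitz theorem for flag varieties, up to finitely many exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the secant defective flag varieties of all simple groups, in all equivariant embeddings, up to finitely many exceptions: they are the classical varieties of matrices of rank one or two. In particular, the Baur–Draisma–de Graaf conjecture holds for all but finitely many Grassmannians, including every Gr(k,N) with 16 ≤ k ≤ N−16. We also prove the Abo–Ottaviani–Peterson conjecture for all but finitely many tensor formats of any given bounded aspect ratio. This gives the exact generic rank in all these cases and settles generic identifiability for all ranks but one.

## 1. Introduction

We work over $\mathbb C$. For an irreducible nondegenerate variety $X\subset\mathbb P(V)$ put
$$n=\dim X,\qquad p=n+1,\qquad D=\dim V .$$
The variety $X$ is *$h$-defective* if its $h$-th secant variety $\sigma_h(X)$ has dimension less than $\min(hp,D)-1$. It is *non-defective* if this happens for no $h$.

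By Terracini's lemma, $\dim\sigma_h(X)+1$ is the dimension of the sum of $h$ general affine tangent spaces. So non-defectivity is decided by the two *critical values* $h=\lfloor D/p\rfloor$ and $h=\lceil D/p\rceil$.

### Previous results

Alexander and Hirschowitz [AH] classified the defective Veronese varieties. The same problem for other homogeneous varieties includes two well-known conjectures.

- Baur, Draisma and de Graaf [BDG] conjectured that $\mathrm{Gr}(k,N)$ with $3\le k\le N/2$ is non-defective unless $(k,N)=(3,7),(4,8),(3,9)$.
- Abo, Ottaviani and Peterson [AOP1] gave a conjectural list of the defective Segre varieties. This follows work of Strassen [St] and Lickteig [Li] on generic tensor rank.

For flag varieties, Barbosa Freire, Casarotti and Massarenti [BCM] proved non-defectivity and identifiability in a range of $h$ that is in general far below $D/p$. The best general result is due to Blomenhofer and Casarotti [BC]: an invariant variety in an irreducible representation is not $h$-defective if $|h-D/p|\ge p$. For $\mathrm{Gr}(3,N)$, [AOP2] leaves a smaller gap, still linear in $N$. These bounds leave the critical values open.

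Complete answers are known for special families. They include:

- $(\mathbb P^m)^3$ [Li] and $(\mathbb P^1)^m$ [CGG];
- several homogeneous varieties of dimension at most three [BD];
- Segre–Veronese varieties with all degrees at least three [ABGO];
- $\mathrm{Fl}(1,2;N)$ embedded by $\mathcal O(1,1)$ [BCI].

To my knowledge, no infinite family of Grassmannians with $3\le k\le N/2$ was known to be non-defective.

### New results

Let $G$ be a simply connected simple group and $\lambda\ne0$ a dominant weight. Let $X_\lambda\subset\mathbb P(V_\lambda)$ be the closed orbit.

Call $(G,\lambda)$ *quadratic* if $G$ is classical, with standard module $E$, and $V_\lambda$ is a summand of $E\otimes E$, $E\otimes E^*$ or $E^*\otimes E^*$. The corresponding varieties are the second Veronese embeddings of projective spaces and quadrics, the ordinary and isotropic Grassmannians of 2-planes, and the point–hyperplane flag varieties.

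**Theorem A.** *Apart from finitely many pairs $(G,\lambda)$, the variety $X_\lambda$ is defective if and only if $(G,\lambda)$ is quadratic.*

The exceptional set is finite over all groups, ranks and weights together. For most pairs the result is explicit.

**Theorem B.** *Let $X\subset\mathbb P(V)$ be one of the following:*

1. *$X_\lambda$ for $SL_N$, with $N$ and $\lambda$ arbitrary;*
2. *$X_\lambda$ for $Spin_N$ or $Sp_N$, with $N\ge24$;*
3. *a Segre variety, or a Segre product of three equivariantly embedded rational homogeneous varieties of dimension at least two.*

*If $\dim V\ge15(\dim X+1)^3$, then $X$ is non-defective.*

*In particular, $\mathrm{Gr}(k,N)$ is non-defective for $16\le k\le N-16$, and the complete flag variety of $\mathbb C^N$ is non-defective in every equivariant embedding for $N\ge7$.*

**Theorem C.** *Fix $C\ge1$. Among the formats $N_1\times\dots\times N_k$ with $k\ge3$, $N_i\ge2$ and $\max N_i\le C\min N_i$, all but finitely many have a non-defective Segre variety.*

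Recall that $X$ is *$h$-identifiable* if a general point of $\sigma_h(X)$ lies on a unique $(h-1)$-plane spanned by $h$ points of $X$.

**Corollary D.** *Let $X\neq\mathbb P(V)$ be one of the non-defective varieties above. Its generic rank is $\lceil D/p\rceil$, and it is $h$-identifiable for all $h\le\lfloor D/p\rfloor-1$.*

*Proof.* The first claim is immediate. By Massarenti–Mella [MM, Theorem 1.5], $X$ is $h$-identifiable if $(h+1)p\le D$, $X$ is not $(h+1)$-defective, and its Gauss map is nondegenerate. The Gauss map of a smooth nonlinear variety is finite [Za]. ∎

Identifiability fails for $h>D/p$, so only $h=\lfloor D/p\rfloor$ remains undecided. We do not determine the finite exceptional sets in Theorems A and C. In particular, the Baur–Draisma–de Graaf conjecture is proved here only up to finitely many cases.

### Method

We let the points collide in triples. The limit of three tangent spaces is a fixed space $S_-$ together with one vector that moves freely in a larger space $S_+$. This reduces the exact problem to two problems, for $S_-$ and for $S_+$, each with about $h/3$ dimensions to spare.

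When $D\ge15p^3$, the stationarity lemma of [BC] solves both. For tensors of order three its error term is too large, and Section 5 improves that term from $O(N^2)$ to $o(N^2)$.

Collisions of double points were used for interpolation in [Ga, GO]. The treatment of the free vectors follows the idea of generic points on flats in matroid theory [Lo]. Specializing most of the points to a subspace of fixed codimension, as in Section 5, goes back to [BO, AOP2].

## 2. General members of a family of subspaces

Let $\alpha_y:\mathbb C^d\to V$ be an algebraic family of linear maps, parametrized by an irreducible variety $Y$. Let $r_j$ be the dimension of the sum of the images of $j$ general members, and put $\delta_j=r_j-r_{j-1}$. The $j$ members are *independent* if $r_j=jd$. For a subspace $Z\subset V$, let $\kappa(Z)$ be the dimension of $\alpha_y^{-1}(Z)$ for general $y$.

Part (a) below is the stationarity argument of [Ad, Ne, BC].

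**Lemma 2.1.** *The sequence $\delta_j$ is non-increasing, and the following hold.*

*(a) If $\delta_{j+1}=\delta_{j+2}$, there is a subspace $Z$ with $\delta_{j+1}=d-\kappa(Z)$ and $r_j=\dim Z+j(d-\kappa(Z))$.*

*(b) For each $s$ there is a subspace $Z$ with $sd-r_s\le(s+d)\kappa(Z)-\dim Z$.*

*(c) For each $s\ge d$ there is a subspace $Z$ with $r_s\ge\dim Z+(s-d)(d-\kappa(Z))$.*

*If a group acts on $Y$ and linearly on $V$, with $\alpha_{gy}=g\alpha_y$, then $Z$ can be chosen invariant.*

*Proof.* Let $W_j$ be the sum of the images at general $y_1,\dots,y_j$. For general $y$, the space $K=\alpha_y^{-1}(W_j)$ has dimension $d-\delta_{j+1}$. This gives monotonicity.

In (a), adding one more general member does not change $K$. By symmetry, neither does replacing one $y_i$ by a new general point. Replacing them all in turn shows that $K=K(y)$ depends only on $y$.

Let $Z$ be the span of the spaces $\alpha_yK(y)$ for general $y$. It is invariant in the equivariant case. We have $Z\subset W_j$ and $\alpha_y^{-1}(Z)=\alpha_y^{-1}(W_j)$. So the images of $j$ general members form a direct sum modulo $Z$, which proves (a).

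Among any $d+2$ consecutive $\delta_j$, two adjacent ones are equal. For (b), apply (a) with $s\le j\le s+d$ and use $sd-r_s\le jd-r_j$. For (c), apply it with $s-d\le j\le s$. ∎

**Corollary 2.2.** *Let $V$ be an irreducible module of dimension $D$ for a connected group. Consider the translates of a subspace of dimension $d>0$. The $\delta_j$ with $0<\delta_j<d$ are distinct. Moreover, $j$ general translates*

- *are independent if $(j-1)d+\binom d2<D$;*
- *span $V$ if $jd\ge D+\binom{d-1}2$.*

*Proof.* In Lemma 2.1(a), $Z$ is $0$ or $V$. This gives the first claim. If $\delta_j<d$, then $D=\sum\delta_i\le(j-1)d+\binom d2$.

If $r_j<D$, then $\delta_{j+1}\ge1$. So the nonzero numbers $d-\delta_i$ with $i\le j$ are distinct and at most $d-2$. Hence $D>r_j\ge jd-\binom{d-1}2$. ∎

## 3. Three colliding points

Let $G$ be connected, $V$ an irreducible $G$-module, and $X\subset\mathbb P(V)$ an irreducible $G$-stable variety. Let $f:(\mathbb C^n,0)\to V\setminus\{0\}$ be a holomorphic lift of a chart at a smooth point. For a 2-plane $\Pi\subset\mathbb C^n$ put
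$$S_0=\langle f(0),\ \partial_wf(0),\ \partial_v\partial_wf(0):v\in\Pi,\ w\in\mathbb C^n\rangle,$$
$$S_+=S_0+\langle\partial_v^3f(0):v\in\Pi\rangle .$$
Then $\dim S_0\le1+n+(2n-1)=3n$ and $\dim S_+\le3n+4$.

**Condition (J).** For some $f$ and $\Pi$, $\dim S_+=3n+4$.

Assume (J). Choose a basis $v_1,v_2$ of $\Pi$ and put
$$S_-=S_0+\langle\partial_{v_1}^3f(0),\ \partial_{v_2}^3f(0)\rangle .$$
Thus $\dim S_\pm=3p\pm1$.

**Lemma 3.1.** *If $v=av_1+bv_2$ with $ab\ne0$, then $S_-+\langle\partial_v^3f(0)\rangle$ is a limit of sums of three affine tangent spaces.*

*Proof.* Take the points $0$, $\epsilon av_1$, $-\epsilon bv_2$ and let $\epsilon\to0$. Difference quotients of $\partial_wf$ show that the limit contains $S_0$. If $y$ and $y+\epsilon z$ are two of the three points, the sum of the tangent spaces contains
$$f(y+\epsilon z)-f(y)-\frac\epsilon2\bigl(\partial_zf(y+\epsilon z)+\partial_zf(y)\bigr)=-\frac{\epsilon^3}{12}\partial_z^3f(0)+O(\epsilon^4).$$
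The three directions $z$ are proportional to $v_1,v_2,v$. So the limit contains the stated space, which has dimension $3p$. ∎

**Proposition 3.2.** *Assume (J), and put $s=\lfloor h/3\rfloor$. Suppose that $s+2$ general translates of $S_-$ are independent and that $s$ general translates of $S_+$ span $V$. Then $X$ is not $h$-defective.*

*Proof.* Take general $g_1,\dots,g_s\in G$ and $z_1,\dots,z_s\in\Pi$. Let $W$ be the sum of the $g_iS_-$ and of $h-3s$ general translates of the affine tangent space at $f(0)$. That tangent space lies in $S_-$, so $\dim W=hp-s$.

Put $w_i=g_i\partial_{z_i}^3f(0)$ and $W'=W+\langle w_1,\dots,w_s\rangle$. By Lemma 3.1 and semicontinuity, $h$ general tangent spaces span a space of dimension at least $\dim W'$. If the $w_i$ are independent modulo $W$, then $\dim W'=hp$ and we are done.

Otherwise, since the parameter space is irreducible, there is an index $i$ such that
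$$w_i\in W+\langle w_j:j\ne i\rangle$$
for general parameters. By symmetry this holds for every $i$. The right side does not depend on $z_i$ and contains $g_iS_-$. Varying $z_i$ shows that it contains $g_iS_+$. Hence $W'\supset\sum g_iS_+=V$. ∎

**Theorem 3.3.** *If (J) holds and $D\ge15p^3$, then $X$ is non-defective.*

*Proof.* Let $h$ be a critical value and $s=\lfloor h/3\rfloor$. Then
$$D-3p+1\le3sp\le D+p-1.\tag{1}$$
Since $p\ge3$, we get $s\ge5p^2-1\ge3p-1+\binom{3p}2$. Therefore
$$(s+1)(3p-1)+\binom{3p-1}2=3sp-s+\binom{3p}2<D$$
and
$$s(3p+1)\ge D+\binom{3p}2 .$$
Corollary 2.2 now gives both hypotheses of Proposition 3.2. ∎

Condition (J) cannot be dropped: $\mathbb P^1\times\mathbb P^1$ embedded by $\mathcal O(2,2a)$ is defective for every $a\geq1$.

## 4. Condition (J) and the proof of Theorem B

For a classical group with standard module of dimension $N$, define the *degree* $|\lambda|$ additively. Put $|\varpi_k|=\min(k,N-k)$ in type $A$, and $|\varpi_k|=k$ in types $B,C,D$, with Bourbaki numbering. For large $N$, the quadratic weights are those of degree two.

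**Proposition 4.1.** *Condition (J) holds in the following cases.*

*(a) $X=X_\lambda$, where $G$ is simple of rank at least two and $\lambda$ is a sum of at least three fundamental weights, repetitions allowed.*

*(b) $X=X_\lambda$ with $|\lambda|\ge3$, where $G=SL_N$ with $N\ge12$, or $G=Spin_N$ or $Sp_N$ with $N\ge24$.*

*(c) $X$ is a Segre product of three varieties of dimension at least two.*

*Proof.* Let $T=T_xX$. Let $I_e\subset S^eT^*$ be the space of degree $e$ terms of hyperplane sections vanishing to order at least $e$ at $x$. Consider the following open conditions on a plane $\Pi\subset T$.

- (K): No nonzero element of $\Pi\cdot T\subset S^2T$ is killed by $I_2$.
- (P$_e$): The restriction $I_e\to S^e\Pi^*$ is onto.

Conditions (K) and (P$_3$) imply (J). Indeed, pair a linear relation among the derivatives defining $S_+$ first with sections of order three and then with sections of order two. By openness, the two conditions may be checked on different planes.

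*Sums of weights.* Let $\lambda=\lambda'+\lambda''$ with both terms nonzero and dominant, and let the rank be at least two. The maps from $X_\lambda$ to $X_{\lambda'}$ and $X_{\lambda''}$ are submersions, and their product is an embedding. Multiplying sections shows that (P$_e$) for $\lambda'$ and (P$_{e'}$) for $\lambda''$ imply (P$_{e+e'}$) for $\lambda$. Conditions (P$_0$) and (P$_1$) always hold.

The two cotangent spaces $T'^*,T''^*$ span $T^*$, and $I_2\supset T'^*\cdot T''^*$. If $T'^*\cap T''^*$ contains independent elements $y,z$, then $I_2\supset\langle y,z\rangle\cdot T^*$. This gives (K) on any plane on which $y,z$ are coordinates.

The dimension of $T'^*\cap T''^*$ is the number of positive roots orthogonal to neither $\lambda'$ nor $\lambda''$. Outside type $A$ there are at least two roots of full support. In type $A$ the number is at least two unless $\lambda',\lambda''$ are multiples of $\varpi_1,\varpi_{N-1}$ in some order. That decomposition can be avoided unless $\lambda=\varpi_1+\varpi_{N-1}$.

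So (K) holds for every non-fundamental weight except this last one. This proves (a). For (b) it remains to show that a fundamental weight $\varpi$ satisfies (P$_e$) for $e\le\min(3,|\varpi|)$, and satisfies (K) if $|\varpi|\ge3$.

*Ordinary and isotropic Grassmannians.* Let $x$ be a $k$-plane $L\subset E$, where we may assume $k\le N/2$. Then $T\subset\mathrm{Hom}(L,E/L)$, and $I_e$ contains the $e\times e$ minors.

For $e\le\min(3,k)$, choose $u_1,\dots,u_e\in L$ and $\phi_1,\phi_2\in T$ such that the $2e$ vectors $\phi_iu_j$ are independent. In type $A$ this is possible because $N-k\ge6$. In the isotropic case, any prescribed values in $\langle u_1,\dots,u_e\rangle^\perp/L$ extend to an element of $T$, and this space has dimension at least six. On $\Pi=\langle\phi_1,\phi_2\rangle$ the minors give all monomials of degree $e$, so (P$_e$) holds.

Now let $e=3$, and suppose $\phi_1\psi_1+\phi_2\psi_2\in S^2T$ is killed by the $2\times2$ minors. This means
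$$\sum_i(\phi_iu\wedge\psi_iu'+\psi_iu\wedge\phi_iu')=0\qquad\text{for all }u,u'\in L.$$
For general $u,u'$ it follows that $\psi_iu\in\langle\phi_1u,\phi_2u,\phi_1u',\phi_2u'\rangle$. Comparing with a third general vector $u''$ gives $\psi_iu=\sum_ja_{ij}(u)\phi_ju$. Substituting gives $a(u')=-a(u)^{\mathsf T}$. So $a$ is constant and skew, and $\phi_1\psi_1+\phi_2\psi_2=0$. This is (K).

*Spinor varieties.* A chart is $\omega\mapsto\exp\omega$, for $\omega\in\bigwedge^2\mathbb C^m$ with $m\ge12$. Let $\Pi=\langle\omega_1,\omega_2\rangle$, where the $\omega_i$ have rank six and independent supports. The products $\omega_1^i\omega_2^j$ with $i+j\le3$ are independent, so (P$_e$) holds for $e\le3$.

Multiplication by $\omega_i$ is injective on $\bigwedge^{\le2}\mathbb C^6$. Hence in degrees at most four, $\bigwedge\mathbb C^m$ agrees with a free $\mathbb C[\omega_1,\omega_2]$-module. So $\omega_1\wedge\psi_1+\omega_2\wedge\psi_2=0$ forces $(\psi_1,\psi_2)=c(\omega_2,-\omega_1)$. This is (K), and (b) follows.

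*Products.* Here $T=T_1\oplus T_2\oplus T_3$. Let $\Pi=\langle v_1,v_2\rangle$ project injectively to each $T_i$. Since $I_3\supset T_1^*T_2^*T_3^*$, condition (P$_3$) holds.

If $I_2$ kills $v_1w_1+v_2w_2$, then the components satisfy $\sum_b(v_b^i\otimes w_b^j+w_b^i\otimes v_b^j)=0$ for $i\ne j$. Thus $w^j=a^jv^j$ for $2\times2$ matrices $a^j$ with $a^j=-(a^i)^{\mathsf T}$ whenever $i\neq j$. The three matrices are then equal and skew, which gives (K). ∎

**Proof of Theorem B.** Rational normal curves are non-defective. By Theorem 3.3, it suffices to check that the other cases missed by Proposition 4.1 have $D<15p^3$.

- If $|\lambda|\le2$, then $D\le N^2$ and $p\ge N-1$.
- Suppose $G=SL_N$ with $N\le11$, and $\lambda$ is a sum of at most two fundamental weights. For some $k$ we have $D\le\binom Nk^2$ and $p\ge k(N-k)+1$. One checks that $\binom Nk^2<15(k(N-k)+1)^3$ for $N\le11$.
- If the factors of a Segre variety cannot be grouped into three products of dimension at least two, then $D\le\max(2p^2,8p,32)$.

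For the Grassmannians, $\binom{32}{16}=601080390>15\cdot257^3$. For $a,b\ge16$, increasing $b$ by one multiplies $\binom{a+b}a$ by $1+a/(b+1)$. It multiplies $(ab+1)^3$ by at most $(1+1/b)^3$, which is smaller. The same holds with $a$ and $b$ exchanged.

For complete flags with $N\ge7$, we have $n\ge21$ and $D\ge2^n>15(n+1)^3$. ∎

## 5. Tensors of order three

### 5.1 Set-up and statement

We consider four kinds of irreducible modules $V=V(E)$ for a group $G=G(E)$. "Traceless" means killed by all invariant contractions.

- **I.** $G=GL(E)$, $SO(E)$ or $Sp(E)$, and $V$ is the traceless part of $S^3E$ or $\bigwedge^3E$.
- **II.** The same groups, and $V$ is the traceless part of $S^{(2,1)}E$.
- **III.** $G=GL(E)$, and $V$ is the traceless part of $S^2E\otimes E^*$ or $\bigwedge^2E\otimes E^*$.
- **IV.** $G=GL(E^1)\times GL(E^2)\times GL(E^3)$ and $V=E^1\otimes E^2\otimes E^3$.

The distinct spaces $E^c$ occurring as tensor factors are called *colours*. There is one colour in I and II, two in III, and three in IV. Let $N$ be the least of their dimensions, and assume that all are at most $CN$.

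A *splitting* $E=E'\oplus F$ is a decomposition of each $E^c$. It is required to be orthogonal for $SO$ and $Sp$, and compatible with duality in III. A *tensor on* a subspace is a tensor all of whose factors lie in that subspace.

Fix a splitting $E=E_0\oplus E_\infty$ with all $\dim E_0^c\le q$, and subspaces $0\ne R\subset R'\subset V(E_0)$. Put
$$S(E)=\mathfrak g(E)R+R'.$$
The block decomposition of $\mathfrak g(E)$ gives
$$S(E)=S(E_0)\oplus\bigoplus_cA_c\otimes E_\infty^c .\tag{2}$$
Here $A_c$ is spanned by the tuples obtained by contracting an element of $R$ with one covector in each of the slots of colour $c$ in turn. Its dimension $\rho_c$ is positive and bounded in terms of $q$.

Let $\Delta(E)$ be the codimension in $V(E)$ of the sum of a largest independent family of translates of $S(E)$. Corollary 2.2 gives $\Delta(E)=O(N^2)$.

**Proposition 5.1.** *For fixed $q$ and $C$, we have $\Delta(E)=o(N^2)$, uniformly in $E_0,R,R'$.*

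In this section, the constants in $O(\cdot)$ and $\asymp$ depend only on $q$ and $C$. So does $\varepsilon>0$, which may decrease from line to line. Constants in $O_t(\cdot)$ may also depend on $t$.

**Lemma 5.2.** *Let $t$ be large, and let $N$ be large in terms of $t$. Let $E=E'\oplus F$ be a splitting with $E_0\subset E'$, $F\subset E_\infty$ and $|\dim F^c-t\dim E^c/N|\le2$. Then*
$$\Delta(E)\le\Delta(E')+O(N).$$

*Proof of Proposition 5.1 from the lemma.* Fix a large even $t$. Apply the lemma along a chain of splittings with dimensions $\lfloor x\dim E^c/N\rfloor$, for $x=N,N-t,N-2t,\dots$, until $x=O_t(1)$. This gives $\Delta(E)\le O(N^2/t)+O_t(1)$. Since $t$ is arbitrary, the proposition follows. ∎

### 5.2 Reduction of Lemma 5.2

Write $G'=G(E')$, $V'=V(E')$ and $S=S(E)$. Decompose $V$ under $G'$ according to tensor degree:
$$V=V'\oplus M\oplus\Sigma,\qquad M=\bigoplus_iM_i,\qquad M_i=F^{c(i)}\otimes Q_i .$$
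The $Q_i$ are distinct irreducible modules of traceless 2-tensors on $E'$. The module $\Sigma$ is a sum of $O_t(1)$ standard, dual standard and trivial modules.

Put $m=\dim M$. Then $\dim M_i=(\mu_i+O(1/t))m$, with the following values. A subscript $0$ denotes the traceless part.

| Case | $M_i$ | $\mu_i$ |
|---|---|---|
| I | $F\otimes S_0^2E'$ or $F\otimes\bigwedge_0^2E'$ | $1$ |
| II | $F\otimes S_0^2E'$ and $F\otimes\bigwedge_0^2E'$ | $1/2,\ 1/2$ |
| III | $F\otimes\mathfrak{sl}(E')$, and $F^*\otimes S^2E'$ or $F^*\otimes\bigwedge^2E'$ | $2/3,\ 1/3$ |
| IV | $F^1\otimes(E'^2\otimes E'^3)$ and its two analogues | $1/3$ each |

For each $i$ we can realize $V$ as a space of 3-tensors so that the projection to $M_i$ has the following form: project slot 1 to $F$, project slots 2 and 3 to $E'$, and discard the trace. In case II we use $V\subset E\otimes S^2E$ or $V\subset E\otimes\bigwedge^2E$. In both of these realizations, the sum of the cyclic permutations of a tensor in $V$ is zero.

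By (2),
$$S=S(E')\oplus U,\qquad U=\bigoplus_cF^c\otimes A_c\subset M.$$
Here $A_c\subset\bigoplus_{c(i)=c}Q_i$ has nonzero projection to each summand.

For a $G'$-submodule $Z$ of $\bar V=V/V'=M\oplus\Sigma$, write $Z\cap M=\bigoplus F_i\otimes Q_i$. Let $k_i$ be the codimension of $F_i$ in $F^{c(i)}$. With $u=\dim U$, the description of $U$ gives
$$\dim(U\cap Z)\le\sum_i\rho_{c(i)}\dim F_i,\qquad u-\dim(U\cap Z)\ge\max_ik_i .\tag{3}$$
In particular, $U$ generates $M$.

Put $d=\dim S$ and $\nu_c=\rho_c\dim E^c/d$. If there is more than one colour, then $\nu_c\le1-\varepsilon$. Let $l$ be the largest number of independent translates of $S(E')$ in $V'$, and put
$$s=\left\lfloor\frac{\dim\bar V-(l+u)u}{d}\right\rfloor .$$

Corollary 2.2 gives $l=\dim V/d+O_t(N)$. Up to factors $1+O(1/t)$, we have $u=td/N$ and $m=3t\dim V/N$. Therefore
$$d\asymp N,\qquad u\asymp t,\qquad l\asymp N^2,\qquad s\asymp tN,\qquad m\asymp tN^2,$$
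and
$$\frac{lu}m=\frac13+O(1/t),\qquad\frac{(s+d)d}m=\frac23+O(1/t),$$
$$\frac{l\rho_{c(i)}}{\dim Q_i}=\frac{\nu_{c(i)}}{3\mu_i}+O(1/t)\le1-\varepsilon.\tag{4}$$

**Claim.** *In $\bar V$, $s$ general $G$-translates of $S$ and $l$ general $G'$-translates of $U$ are jointly independent.*

The $l$ corresponding translates of $S(E')$ are independent in $V'$. So the Claim produces $s+l$ independent translates of $S$ in $V$. Hence $\Delta(E)\le\Delta(E')+u^2+d$, which proves Lemma 5.2.

### 5.3 Proof of the Claim

For $Z\subset\bar V$, let $\kappa(Z)$ be the dimension of $\{\tau\in gS:\bar\tau\in Z\}$ for general $g\in G$. Put $H=gE_0$, and let $H^\perp$ be its annihilator. We use two facts.

**(F1)** A fixed space of covectors of colour $c$, of dimension at least $2q$, restricts onto $(H^c)^*$ for general $g$.

This is clear for general linear groups. For $SO$ and $Sp$, choose the images of a basis of $E_0$ one at a time and apply Witt's theorem. The admissible $j$-th vectors span a space of codimension at most $j-1$. The subspace to be avoided has codimension at least $2q-j+1>j-1$.

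**(F2)** By (2), every $\tau\in gS$ vanishes when two of its arguments lie in $H^\perp$. So its contraction with any covector has rank at most $2q$, and its contraction with a covector in $H^\perp$ is a tensor on $H$.

**Step 1.** *For every $G'$-submodule $Z\subset\bar V$ with $Z\cap M\ne0$,*
$$\dim Z-(s+d)\kappa(Z)\ge\min\bigl\{l\dim(U\cap Z)+\varepsilon N^2,\ \ lu-O(N^2)\bigr\}.\tag{5}$$

Call $i$ *large* if $k_i\ge2q$. Call a colour *visible* if it occurs in slot 2 or 3 for some large $i$.

Let $\tau\in gS$ with $\bar\tau\in Z$, and let $i$ be large. Take a covector $\phi$ on $F^{c(i)}$ that kills $F_i$. The restriction of $\tau(\phi,\cdot,\cdot)$ to covectors on $E'$ has zero traceless part. It has bounded rank by (F2), so it is zero.

Now put $\chi\in E'^*\cap H^\perp$ in slot 2 or 3. By (F1) and (F2), this contraction of $\tau$ vanishes identically. If slot 1 has the colour of $\chi$, the contraction there vanishes too. This follows from symmetry in I and III, and from the cyclic identity in II.

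So for each visible $c$, the component of $\tau$ in $g(A_c\otimes E_\infty^c)$ is killed by $E'^*\cap H^\perp$. This subspace has codimension $O(t)$ in $H^\perp$. Hence
$$\kappa(Z)\le\sum_{c\text{ invisible}}\nu_cd+O(t).$$
There are three cases.

*No $i$ is large.* Then $\dim Z\ge\dim\bar V-O(N^2)$. Since $\kappa(Z)\le d$, the left side of (5) is at least $lu-O(N^2)$.

*All colours are visible.* Then $(s+d)\kappa(Z)=O_t(N)$. By (3) and (4),
$$\dim Z-l\dim(U\cap Z)\ge\varepsilon\dim(Z\cap M),$$
and $\dim(Z\cap M)$ is at least a constant multiple of $N^2$. This gives (5).

*Some $i$ is large and some colour is invisible.* Then we are in case III or IV, exactly one $i$ is large, $\mu_i=1/3$, and only $c(i)$ is invisible. Put $\nu=\nu_{c(i)}$ and $y=k_i/\dim F^{c(i)}\le1$. Up to an error $O(1/t)$,
$$\frac{\dim Z-(s+d)\kappa(Z)-l\dim(U\cap Z)}m\ge\Bigl(1-\frac y3\Bigr)-\frac{2\nu}3-\frac{1-\nu y}3=\frac{(1-\nu)(2-y)}3 .$$
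The right side is at least $\varepsilon$. This proves (5).

**Step 2.** *The $s$ general translates of $S$ are independent in $\bar V$.*

By Lemma 2.1(b), it suffices to show $(s+d)\kappa(Z)\le\dim Z$ for every $G'\times G(F)$-submodule $Z$. If $Z\cap M\ne0$, this follows from (5), because $lu\asymp tN^2$ and $t$ is large.

Otherwise $Z\subset\Sigma$. Let $\tau\in gS$ with $\bar\tau\in Z$. As in Step 1, $\tau$ vanishes whenever one argument lies in $F^*$ and two lie in $E'^*$. By (F1) and (F2), all its contractions with $E'^*\cap H^\perp$ and with $F^*\cap H^\perp$ vanish. So $\tau$ is a tensor on the sum of the projections of $H$ to $E'$ and $F$. Thus $\kappa(Z)\le(2q)^3$.

Suppose $\tau$ also vanishes whenever two arguments lie in $F^*$ and one lies in $E'^*$. Then it is the sum of a tensor on $E'$ and a tensor on $F$. By (F1) we have $H\cap E'=H\cap F=0$, so $H^\perp$ projects onto both $E'^*$ and $F^*$. Then (F2) forces $\tau=0$.

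Hence, if $\kappa(Z)>0$, some such $\tau$ has a nonzero component of type $E'\otimes F\otimes F$. By the rank bound in (F2), this component stays nonzero after discarding the trace on $F$. Every irreducible summand of $E'\otimes(F\otimes F)_0$ has dimension at least $\varepsilon t^2N$. So
$$\dim Z\ge\varepsilon t^2N>(s+d)(2q)^3$$
for large $t$. This completes Step 2.

Let $W\subset\bar V$ be the sum of these translates, so that $\dim W=sd$.

**Step 3.** *For general $W$, every nonzero $G'$-submodule $Z_0\subset M$ satisfies*
$$W+Z_0=\bar V\qquad\text{or}\qquad\dim(W+Z_0)\ge sd+l\dim(U\cap Z_0)+\varepsilon N^2.\tag{6}$$

The submodules of $M$ form a finite union of products of Grassmannians, of dimension at most $b=O_t(1)$. If the assertion fails, then for some fixed $Z_0$, (6) fails on an irreducible locally closed subset of $G^s$ of codimension at most $b$.

Such a subset dominates a product of $s-b$ of the factors. To see this, project to the first $j$ factors for $j=1,\dots,s$, and discard the indices at which the dimension of the image grows by less than $\dim G$. There are at most $b$ of them.

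So it suffices to prove (6) for fixed $Z_0$, with $W$ replaced by the sum $W_1$ of $s-b$ general translates.

Lemma 2.1(b), applied in $\bar V/Z_0$, gives a submodule $Z\supset Z_0$ with
$$\dim(W_1+Z_0)\ge(s-b)d+\dim Z-(s+d)\kappa(Z).$$
By (5), the second alternative of (6) holds unless $u-\dim(U\cap Z_0)=O(1)$.

In that remaining case, (3) shows that $Z_0$ has codimension $O(N^2)$ in $\bar V$. Lemma 2.1(c) gives a submodule $Z\supset Z_0$ with
$$\dim(W_1+Z_0)\ge\dim Z+(s-b-d)(d-\kappa(Z)).\tag{7}$$
We show that $Z=\bar V$. Since $V$ is irreducible, a general translate $gR$ has nonzero image in any fixed nonzero quotient of $V$. Also $gS\supset\mathfrak g'(gR)$.

If $\bar V/Z$ has a nontrivial irreducible summand, then $d-\kappa(Z)\ge\varepsilon N$, because nonzero $G'$-orbits in that summand have dimension at least $\varepsilon N$. The right side of (7) is then at least
$$\dim\bar V-O(N^2)+\varepsilon tN^2>\dim\bar V,$$
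which is impossible.

If $\bar V/Z$ is nonzero and trivial, it has dimension $O_t(1)$ and $d-\kappa(Z)\ge1$. Again (7) is impossible. Thus $Z=\bar V$, and (7) gives $W_1+Z_0=\bar V$.

**Step 4.** *Let $Z\subset\bar V$ be any linear subspace, and let $a=\dim(gU\cap Z)$ for general $g\in G'$. There is a submodule $Z_0\subset M$ with*
$$\dim(U\cap Z_0)\ge a,\qquad\dim(Z+Z_0)\le\dim Z+O_t(N).$$

The pairs $(g,w)\in G'\times U$ with $gw\in Z$ form a vector bundle of rank $a$ over an open subset of $G'$. Every nonempty fibre of its projection to $U$ has dimension at least $\dim G'-u$. So there are independent $w_1,\dots,w_a\in U$ such that each set $\{g:gw_j\in Z\}$ has a component of codimension at most $u$. Let $Z_0$ be the submodule that they generate.

Fix $w=w_j$, and let $M_w$ be the submodule generated by $w$. Call the images under $g$ of fixed bases of the $E_0^c$ the *frame* of $g$. The frames form a $G'$-orbit of codimension $O(1)$ in an affine space $\mathbb A^L$ with $L=O(N)$. The vector $gw$ is a quadratic polynomial in the frame.

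A linear form $\phi$ on $M_w$ is determined by the function $g\mapsto\phi(gw)$. So the forms vanishing on $M_w\cap Z$ inject into the quadratic polynomials vanishing on a fixed irreducible subvariety of $\mathbb A^L$ of codimension $e=O_t(1)$.

Some $L-e$ coordinates are algebraically independent on that subvariety. So these polynomials form a space of dimension at most
$$\binom{L+2}2-\binom{L-e+2}2=O_t(N).$$
Thus $M_w\cap Z$ has codimension $O_t(N)$ in $M_w$. Summing over the $a\le u$ vectors $w_j$ proves Step 4.

**Step 5.** Suppose that $l$ general translates of $U$ are not independent modulo $W$. Apply Lemma 2.1(b) in $\bar V/W$, with no group action. It gives a subspace $Z\supset W$ with
$$\dim Z<sd+(l+u)a,\tag{8}$$
where $a$ is the general value of $\dim(gU\cap Z)$. In particular $a>0$.

Take $Z_0$ from Step 4. Then $\dim(W+Z_0)\le sd+la+O_t(N)$, which excludes the second alternative of (6). So $W+Z_0=\bar V$.

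Since $\dim\bar V\ge sd+(l+u)u$, we get $l(u-a)\le O_t(N)$. As $l\asymp N^2$, this forces $a=u$. Then $Z$ contains all translates of $U$, hence contains $M$, and so $Z=\bar V$. This contradicts (8).

The Claim follows, and with it Lemma 5.2 and Proposition 5.1. ∎

### 5.4 Non-defectivity

**Theorem 5.3.** *Fix $C$. In cases I–IV, the closed orbit $X\subset\mathbb P(V)$ is non-defective for all large $N$.*

*Proof.* Condition (J) holds by Proposition 4.1. We first check that $S_-$ and $S_+$ have the form $S(E)$.

The space $S_0$ is spanned by the values and first $\Pi$-derivatives at $0$ of the local sections of the bundle of affine tangent spaces. This bundle is generated by the sections $\xi f$ with $\xi\in\mathfrak g$. Hence
$$S_0=\mathfrak gR,\qquad R=\langle f(0),\ \partial_vf(0):v\in\Pi\rangle .$$

Write $f(y)=\gamma(y)f(0)$, with $\gamma$ a holomorphic map to $G$. The tensor $f(0)$ is built from at most three vectors or covectors. So the derivatives of $f$ along $\Pi$ of order at most three involve at most thirty. They therefore lie in $V(E_0)$ for a splitting with $q=60$. Thus Proposition 5.1 applies to $S_\pm$.

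Let $h$ be a critical value, and now put $s=\lfloor h/3\rfloor\asymp N^2$. Since $p\asymp N$, (1) gives
$$(s+2)(3p-1)\le D-\varepsilon N^2,\qquad s(3p+1)\ge D+\varepsilon N^2 .$$
By the first inequality and Proposition 5.1, $s+2$ general translates of $S_-$ are independent.

A largest independent family of translates of $S_+$ leaves codimension $\Delta=o(N^2)$. By Corollary 2.2, the subsequent nonzero increments $\delta_j$ are distinct. Their sum is $\Delta$, so there are at most $\sqrt{2\Delta}=o(N)$ of them. Hence $D/(3p+1)+o(N)$ general translates of $S_+$ span $V$. By the second inequality, this number is at most $s$.

Proposition 3.2 now applies. ∎

## 6. Proofs of Theorems A and C

**Proof of Theorem A.** For $SL_2$, the varieties are rational normal curves. For any other fixed $G$, the dimension $n$ is bounded, and all but finitely many $\lambda$ satisfy both Proposition 4.1(a) and $D\ge15p^3$. Theorem 3.3 applies to them. So it suffices to prove the equivalence for all $\lambda$ when $G$ is classical and $N$ is sufficiently large.

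*Degree 1.* The variety is a projective space or a smooth quadric, and is non-defective.

*Degree 2.* The points of $X$ are $N\times N$ matrices of rank $r\in\{1,2\}$, and $D/p=N/(2r)+O(1)$. A general element of $V$ has rank at least $N-1$. So $\sigma_h(X)\ne\mathbb P(V)$ for $h=\lceil D/p\rceil$, and $X$ is defective.

*Degree 3.* Up to duality these are cases I–III, and Theorem 5.3 applies.

*Degree at least 4.* By Theorem B it suffices to show $D\ge15p^3$. Weights of a fixed degree fall into finitely many families, indexed by partitions or pairs of partitions. In each family, $D\asymp N^{|\lambda|}$ and $p=O(N)$. This settles $4\le|\lambda|\le7$.

For $|\lambda|\ge8$ we use $p\le N^2$, so it suffices to bound $D$ below by a constant multiple of $N^7$. By Weyl's formula, $\dim V_\lambda\ge\dim V_\mu$ whenever $\mu$ and $\lambda-\mu$ are dominant.

If $\lambda$ involves a fundamental weight $\mu$ of degree at least eight, the dimension formulas for fundamental representations give $\dim V_\mu\ge\binom N8/N$ for large $N$. Otherwise we can choose $\mu$ with $8\le|\mu|\le14$, and then $\dim V_\mu$ is at least a constant multiple of $N^8$. ∎

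**Proof of Theorem C.** Put $N=\min N_i$. For $k=3$, apply case IV of Theorem 5.3.

For $k\ge4$, we have $D\ge N^k$ and $p\le kCN$. The inequality $N^{k-3}\ge15k^3C^3$ fails for only finitely many pairs $(k,N)$ with $k\ge4$ and $N\ge2$. Each such pair accounts for finitely many formats, and Theorem B covers all the others. ∎
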